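# The equations of orthogonal and symplectic nilpotent orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal generators of the ideal of every nilpotent conjugacy class closure for the complex groups $O(V)$ and $Sp(V)$, whether or not the closure is normal. They are traces, together with explicit sums of minors and of Pfaffians. We also find generators for the two components of a very even class. With Weyman's theorem in type A, this gives the equations of all nilpotent orbit closures in the classical Lie algebras.

## 1. Introduction

### Known results

Kostant [Ko] showed that the ideal of the nilpotent cone is generated by invariants. De Concini and Procesi [DP] asked for the ideals of the other nilpotent orbit closures in $\mathfrak{gl}_N$. Weyman [W1] found generators. His conjectured minimal list was disproved in [BFR] and corrected by Huang [H2].

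Outside type A, the known cases are special families:

- the nilpotent cone and the minimal orbit (Kostant);
- the subregular orbit (Broer [Br]);
- the Richardson orbits attached to orthogonal short simple roots (Johnson and Sommers [JS]);
- the families treated in [W2, Ch. 8].

Tanisaki [T] and Hoang [Ho] studied the intersection with a Cartan subalgebra for certain orbits, Hoang using symplectic Pfaffians. To my knowledge, no generating set was known for a general orbit in type B, C or D.

One obstacle is that many of these closures are not normal, while the geometric method of [W2] computes the normalization. Huang [H1] proposed Kalman varieties as a testing ground for this problem. We instead eliminate variables from the Kraft–Procesi construction [KP], which presents the coordinate ring itself.

### Notation

Let $V$ be a complex vector space of dimension $N$ with a nondegenerate symmetric or skew form. Let $G=O(V)$ or $Sp(V)$, with Lie algebra $\mathfrak g$. Put $S=\mathbb C[\mathfrak g]$, let $X$ be the generic element of $\mathfrak g$, and set
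$$\beta_k(u,v)=\langle u,X^kv\rangle .$$
Call an integer $k\ge0$ *symmetric* or *skew* according to the symmetry of $\beta_k$. The two types alternate. The least skew integer is $\kappa=1$ for $O(V)$ and $\kappa=0$ for $Sp(V)$.

Let $\mathcal O_\lambda$ be the nilpotent $G$-orbit of Jordan type $\lambda$, and let $I_\lambda\subset S$ be its ideal. Let $c_1\ge c_2\ge\cdots$ be the column lengths of $\lambda$. Then $n_i=\sum_{j>i}c_j$ is the rank of $X^i$ on $\mathcal O_\lambda$. Put $\nu_i=n_i$ for symmetric $i$, and $\nu_i=n_i/2$ for skew $i$.

For $1\le m\le\nu_i+1$ we define a $G$-map $R_{i,m}$ with values in $S$. Here $[z^r]$ denotes the coefficient of $z^r$.

- For symmetric $i$, it is the map on $\Lambda^mV\otimes\Lambda^mV$ given by
$$R_{i,m}=[z^{\nu_i+1-m}]\ \det\big(\langle u_s,X^i(1-zX)^{-1}v_t\rangle\big)_{s,t\le m}.$$
Its degree is $\delta_i(m)=n_i+1+(i-1)m$.

- For skew $i$, it is the map on $\Lambda^{2m}V$ given by
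$$R_{i,m}=[z^{\nu_i+1-m}]\ \operatorname{Pf}\big(\langle u_s,X^i(1-zX^2)^{-1}u_t\rangle\big)_{s,t\le 2m}.$$
Its degree is $\delta_i(m)=n_i+2+(i-2)m$.

We use these formulas for $\delta_i(m)$ for all $i,m\ge0$.

### Results

**Theorem A.** *The ideal $I_\lambda$ is generated by the traces $\operatorname{tr}X^k$, $k\ge1$, and the images of the maps $R_{i,m}$, $1\le i\le\lambda_1$.*

For $a\ge b\ge0$, let $\mathbb S_{a,b}V$ be the Schur module with two columns of lengths $a,b$, and let $V_{[a,b]}$ be its traceless part. The nonzero $V_{[a,b]}$ are pairwise non-isomorphic irreducible $G$-modules [Wey]. Recall that $\Lambda^mV\otimes\Lambda^mV=\bigoplus_{a+b=2m}\mathbb S_{a,b}V$.

**Theorem B.** *The ideal $I_\lambda$ is minimally generated by the following nonzero irreducible representations.*

**(a)** *The invariants $\operatorname{tr}X^{2k}$ with $2\le 2k\le\lambda_1$.*

**(b)** *The spaces $R_{i,m}(V_{[a,b]})$, where $i$ is symmetric, $1\le i\le\lambda_1$, $a+b=2m$, and*
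$$c_{i+1}<b\le a<c_i,\qquad a\le n_i+1,\qquad a\equiv n_i+1\pmod 2 .$$

**(c)** *The spaces $R_{i,m}(V_{[2m,0]})$, where $i$ is skew, $2\le i\le\lambda_1$, and*
$$c_{i+1}+c_{i+2}<2m\le\min(c_{i-1}+c_i,\ n_i+2),\qquad 2m<c_{\kappa+1}+c_{\kappa+2}.$$

**(d)** *If $G=O(V)$ and $c_1\ge2$, the Pfaffians of $\beta_1$ of size $n_1+2$. These span the image of $R_{1,\nu_1+1}$.*

For example, the non-normal closure of type $(3,3,1,1)$ in $\mathfrak{sp}_8$ has minimal generators $\mathbb C$, $V_{[1,1]}$, $V_{[4,0]}$, $V_{[3,3]}$, in degrees $2,3,4,5$.

The orbit $\mathcal O_\lambda$ is connected unless $G=O(V)$ and all parts of $\lambda$ are even. In that *very even* case it splits into two $SO(V)$-orbits. View the odd powers of $X$ as elements of $S\otimes\Lambda^2V$. Let $\mathcal P_m$ be the span of all $m$-fold wedge products of $X,X^3,\dots,X^{\lambda_1-1}$, with repetitions allowed. Let $*$ be the Hodge star.

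**Theorem C.** *Let $\lambda$ be very even and $x_0\in\mathcal O_\lambda$. The ideal of $SO(V)\cdot x_0$ is generated by $I_\lambda$ and the coordinates of the tensors $F-*F'$, where $0\le m\le N/2$ and $(F,F')\in\mathcal P_m\times\mathcal P_{N/2-m}$ satisfies the linear condition $F(x_0)=*F'(x_0)$.*

Minimality is not claimed in Theorem C.

Restricting Theorem A to diagonal matrices gives an analogue of the De Concini–Procesi–Tanisaki presentation for every $\lambda$. Write $h_p$ for the complete symmetric polynomial. Let $x_s$ be the standard coordinates on a Cartan subalgebra $\mathfrak h$.

**Corollary.** *The scheme $\overline{\mathcal O}_\lambda\cap\mathfrak h$ is defined by the even power sums and the following polynomials, for $1\le i\le\lambda_1$ and $1\le m\le\nu_i+1$:*

- *for symmetric $i$, $(y_1\cdots y_m)^i\,h_{\nu_i+1-m}(y_1,\dots,y_m)$, where the $y$'s are any $m$ of the $N$ diagonal entries;*
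- *for skew $i$, $(x_{s_1}\cdots x_{s_m})^i\,h_{\nu_i+1-m}(x_{s_1}^2,\dots,x_{s_m}^2)$, where $s_1<\dots<s_m$.*

## 2. Elimination along the Kraft–Procesi tower

Let $\mathbf d=(d_1,d_2,\dots)$ be nonnegative integers, almost all zero, with $d_i$ even for skew $i$. Put $V_0=V$. Let $V_i$ have dimension $d_i$ and a nondegenerate form of the type of $i$. Let $H$ be the product of the full isometry groups of the $V_i$, $i\ge1$.

The *tower* $Z(\mathbf d)$ is the scheme of maps $B_i:V_{i-1}\to V_i$ satisfying
$$\mu_i:=B_iB_i^*-B_{i+1}^*B_{i+1}=0\qquad(i\ge1).$$
Adjoints are defined by $\langle Bu,v\rangle=\langle u,B^*v\rangle$. Put $X=B_1^*B_1$ and $X_i=B_iB_i^*$. For $u\in V$ put $\bar u=B_i\cdots B_1u\in V_i$. In $\mathbb C[Z(\mathbf d)]$ we have
$$X_i\bar u=\overline{Xu},\qquad \langle\bar u,X_i^k\bar v\rangle=\beta_{i+k}(u,v).$$
For $k\ge1$ we also have $\operatorname{tr}X^k=\operatorname{tr}X_1^k=\operatorname{tr}X_2^k=\dots=0$. So there is a homomorphism
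$$A:=S/(\operatorname{tr}X^k:k\ge1)\longrightarrow\mathbb C[Z(\mathbf d)].$$

Write $Z=Z(n_1,n_2,\dots)$. We use the following theorem [KP, Theorem 5.3].

**(K1)** *$Z$ is a reduced complete intersection with respect to the Lie algebra valued equations $\mu_i$, and $\mathbb C[Z]^H=S/I_\lambda$.*

We also use the fundamental theorems of invariant theory [Wey]. The *Gram tensor of rank $n$* is the multilinear form $\det(\langle x_s,y_t\rangle)_{s,t\le n+1}$ for a symmetric form, and $\operatorname{Pf}(\langle x_s,x_t\rangle)_{s,t\le n+2}$ for a skew form.

The first theorem (FFT) says that invariant multilinear forms are spanned by complete contractions, indexed by matchings of the slots. The second (SFT) says that, in dimension $n$, the relations among these are spanned by products of the rank $n$ Gram tensor with a matching of the other slots. Contracting such relations with matrices is the idea behind the Procesi–Razmyslov theory of trace identities [P].

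**Definition.** Let $i\ge0$, and let $Y$ be a skew-adjoint operator on a space with a form of the type of $i$. In the rank $n$ Gram tensor, contract some pairs of slots with powers $Y^k$, $k\ge1$. In the remaining $2m$ *open* slots, insert vectors $Y^{k_s}u_s$. The expansion is a universal polynomial in the $\operatorname{tr}Y^k$, $k\ge1$, and the $\langle u_s,Y^ku_t\rangle$. Replace the former by $0$ and the latter by the symbols $\beta_{i+k}(u_s,u_t)$. The result is a *Gram expression of level $i$ and rank $n$*.

A Gram expression with no open slots is zero. The following principle is immediate from the definition.

**(V)** *A Gram expression vanishes under any substitution $\beta_{i+k}(u,v)\mapsto\langle\bar u,Y^k\bar v\rangle$ in which the space has dimension at most $n$ and the positive powers of $Y$ have trace zero.*

For $i\ge1$, let $J_i(n)\subset A$ be the ideal generated by the Gram expressions of level $i$ and rank $n$.

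**Proposition 2.1.** *The kernel of $A\to\mathbb C[Z(\mathbf d)]$ is $\sum_{i\ge1}J_i(d_i)$.*

*Proof.* The sum lies in the kernel by (V). For the converse, write the polynomial ring in the entries of the $B_i$ as a sum of spaces of coinvariants:
$$\mathcal B=\bigoplus_{(r_i)}\Big(V^{\otimes r_1}\otimes\bigotimes_{i\ge1}V_i^{\otimes(r_i+r_{i+1})}\Big)_{\prod\mathfrak S_{r_i}}.$$
For $i\ge1$, replace the tensor power of $V_i$ by the space of formal combinations of matchings of its slots, with signs if $i$ is skew. Call the resulting space $\mathcal F$. By the FFT and SFT, $\mathcal F\to\mathcal B^H$ is onto, and its kernel is spanned by diagrams containing a Gram tensor of rank $d_i$ at some $V_i$.

A diagram of matchings is a product of cycles $\operatorname{tr}w$ and paths $\langle u,wv\rangle$. Here $u,v\in V$, and $w$ is a nonempty word in the $B_i$ and $B_i^*$. Define $\pi:\mathcal F\to A$ multiplicatively, sending each cycle to $0$ and each path of length $2k$ to $\beta_k(u,v)$. This is well defined: since $B_i^{**}=-B_i$, reversing such a path produces the same sign as transposing $\beta_k$.

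In a diagram containing a Gram tensor at $V_i$, each slot of that tensor starts a nonempty path. The path either reaches another slot and has length $2k>0$, or reaches a vector $u\in V$ and has length $i+2k$. Replacing it by $X_i^k$ or $X_i^k\bar u$ does not change the value of $\pi$. So $\pi$ sends the diagram into $J_i(d_i)$.

By complete reducibility and the FFT, the invariants in the ideal $(\mu_1,\mu_2,\dots)$ are spanned by differences of two diagrams, one obtained from the other by replacing a subword $B_iB_i^*$ with $B_{i+1}^*B_{i+1}$. The map $\pi$ kills these differences.

Now let $f\in S$ map to zero in $\mathbb C[Z(\mathbf d)]$. Then $f(B_1^*B_1)\in\mathcal F$ is a sum of such differences and of diagrams containing Gram tensors. Its image under $\pi$ is the class of $f$. ∎

The ideal $J_i(n)$ is zero in degrees below $\max(i,n/2+1)$. Call a tower *large* if $d_j=2D$ for all $1\le j\le D$, where $D$ exceeds the degrees and levels under consideration. Proposition 2.1 gives two tests.

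- An identity in $A$ can be checked in a large tower.
- Membership in $J_i(n)$ can be checked in a tower that is large except that $d_i=n$.

From now on, Gram expressions of level $i$ have rank $n_i$. Put $J_i=J_i(n_i)$ and $J_0=0$. Let $J_{i,m}\subset J_i$ be generated by the expressions with at most $2m$ open slots. By (K1), $I_\lambda$ is the preimage in $S$ of $\sum_iJ_i$.

## 3. Summing the Gram expressions

Fix $i$ and write $\nu=\nu_i$. If $i$ is skew, let $E=\mathbb C$ with its symmetric form. If $i$ is symmetric, let $E=\mathbb C^2$ with its symplectic form. We write $\Omega$ for tensor product forms.

If $U$ has a form of the type of $i$, then $U\otimes E$ is symplectic. For a self-adjoint operator $T$ on it, let $q_T$ be the 2-form $\Omega(\cdot,T\cdot)$, and put $q=q_1$. Up to a nonzero scalar, the Gram tensor is the exterior power $q^{\nu+1}$.

Let $\Delta_T$ be contraction with the bivector corresponding to $T$, normalized by $\Delta_Tq=-\frac12\operatorname{tr}T$. We use the standard fermionic Gaussian formula
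$$e^{z\Delta_T}e^{q}=\det(1-zT)^{1/2}\,\exp q_{(1-zT)^{-1}}.$$
To verify it, note that a generic $T$ is an orthogonal sum of scalars $t$ on symplectic planes. On each plane both sides equal $1-zt+q$.

If all positive powers of $T$ have trace zero, the determinant is $1$, and so
$$\frac{\Delta_T^r\,q^{r+m}}{r!\,(r+m)!}=\frac1{m!}\,[z^r]\,\big(q_{(1-zT)^{-1}}\big)^m. \tag{1}$$

Over $A$ we have $X^N=0$, so power series can be evaluated at $X$. Call $T\in\operatorname{End}(E)[[x]]$ *self-adjoint* if $T(-x)^*=T(x)$. For such $T$, let
$$Q(T)=\Omega(\cdot,X^iT(X)\,\cdot)\in A\otimes\Lambda^2(V\otimes E)^*.$$
In a tower, this is the pullback of $q_{T(X_i)}$ under $u\mapsto\bar u$. For $1\le m\le\nu+1$ put
$$\Gamma_m(T)=[z^{\nu+1-m}]\ Q\big((1-zT)^{-1}\big)^m .$$

Contracting two slots of the Gram tensor with $Y^k$ amounts to applying $\Delta_{T(Y)}$ for a self-adjoint monomial $T$ of degree $k$. These operators commute, so their products are spanned by powers. Inserting $X_i^k\bar u=\overline{X^ku}$ into an open slot only forms $A$-linear combinations of coordinates. Applying (1) in a large tower therefore gives the following for $i\ge1$.

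**(G)** *The ideal $J_{i,m}$ is generated by the coordinates of the $\Gamma_{m'}(T)$, for $m'\le m$ and self-adjoint polynomials $T$ with $T(0)=0$.*

Put $T_0=x^2$ for skew $i$. For symmetric $i$, put $T_0=x\tau$ with $\tau=\operatorname{diag}(-1,1)$. Let
$$\gamma_k=Q(T_0^k),\qquad L_i=\sum_{k\ge0}\gamma_kz^k .$$
Up to sign, the coordinates of $L_i^m/m!$ are the determinants or Pfaffians of Section 1. So $\Gamma_m(T_0)$ is a nonzero multiple of $R_{i,m}$.

**Proposition 3.1.** *Let $i\ge1$. The ideal $J_{i,m}$ is generated by the images of the $R_{i,m'}$ with $m'\le m$. It is also the smallest ideal modulo which $\deg_zL_i^{m'}\le\nu_i-m'$ for all $1\le m'\le m$.*

A negative degree bound means that the polynomial vanishes.

*Proof.* Let $\mathfrak a_m\subset J_{i,m}$ be the ideal generated by these images. Define a linear map $\ell_m$ on $\mathbb C[x_1,\dots,x_m]/(x_1^N,\dots,x_m^N)$ by
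$$\ell_m(x_1^{k_1}\cdots x_m^{k_m})=\gamma_{k_1}\cdots\gamma_{k_m}.$$
Then $[z^p]L_i^m=\ell_m(h_p)$.

*Step 1. If $h$ is symmetric and $\ell_m(h)\equiv0$ modulo an ideal of $A$, then $\ell_m(gh)\equiv0$ for all $g$.*

Since $\ell_m$ is symmetric, we may symmetrize $g$. It then suffices to treat $g=\sum_sx_s^k$. Multiplication by this $g$ corresponds to an $A$-linear derivation of the exterior algebra sending each $\gamma_j$ to $\gamma_{j+k}$. For skew $i$, such a derivation is induced by $\frac12X^{2k}$. For symmetric $i$, it is induced by $X^k$ acting on the second copy of $V$.

*Step 2. If $p+m>\nu$, then $\ell_m(h_p)\equiv0$ modulo $\mathfrak a_m$.*

For $p+m=\nu+1$ this holds by definition. The rest follows by induction on $p+m$, from Step 1 and
$$h_p(x_1,\dots,x_m)=x_mh_{p-1}(x_1,\dots,x_m)+h_p(x_1,\dots,x_{m-1}).$$

*Step 3. If $\phi$ is a power series with $\phi(0)=0\ne\phi'(0)$, then $\Gamma_m(\phi(T_0))\equiv0$ modulo $\mathfrak a_m$.*

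Put $r=\nu+1-m$. This element equals $\ell_m\big(h_r(\phi(x_1),\dots,\phi(x_m))\big)$. By Steps 1 and 2, it suffices to show that $h_r(\phi(x_1),\dots,\phi(x_m))$ vanishes in
$$\mathcal R=\mathbb C[x_1,\dots,x_m]/(x_1^N,\dots,x_m^N,h_r,h_{r+1},\dots).$$
For nilpotent $y_1,\dots,y_m\in\mathcal R$ we have
$$\frac{w^{r+m-1}}{\prod_s(w-y_s)}=\sum_{p\ge0}h_p(y)\,w^{r-1-p}.$$
So $h_p(y)=0$ for all $p\ge r$ exactly when $\prod_s(w-y_s)$ divides $w^{r+m-1}$ in $\mathcal R[[w]]$. This holds for $y_s=x_s$.

Now $\phi(w)-\phi(x_s)$ is a unit times $w-x_s$, and $\phi(w)$ is a unit times $w$. Hence $\prod_s(\phi(w)-\phi(x_s))$ divides $\phi(w)^{r+m-1}$. Taking $\phi(w)$ as the new variable gives the divisibility for $y_s=\phi(x_s)$.

*Step 4. For every $T$ in (G), $\Gamma_m(T)\equiv0$ modulo $\mathfrak a_m$.*

The element $\Gamma_m(T)$ depends polynomially on the coefficients of $T$, so we may take these generic. If $i$ is skew, then $T=\phi(T_0)$ and Step 3 applies.

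If $i$ is symmetric, then $T=f(x^2)+xg(x^2)$, with $f$ scalar and $g$ traceless. Generically $g(0)$ has distinct eigenvalues, so some $P\in SL_2(\mathbb C[[x^2]])$ diagonalizes $g(x^2)$. Then $P^{-1}TP=\phi(T_0)$ with $\phi$ as in Step 3.

Because $P$ is even and has determinant $1$, the operator $P(X)$ is an isometry of $A\otimes V\otimes E$. It commutes with $X$. It therefore pulls $\Gamma_m(T)$ back to $\Gamma_m(\phi(T_0))$, and the coordinates of these two forms generate the same ideal.

By (G), $J_{i,m}=\mathfrak a_m$. Step 2 gives the second assertion. ∎

For $i\ge\lambda_1$, the ideal $J_i$ is generated by the entries of $X^i$. Levels above $\lambda_1$ are thus redundant, and **Theorem A follows.**

## 4. The list in Theorem B generates

Let $\mathfrak j\subset A$ be generated by (b), (c) and (d). We show that $\mathfrak j$ contains every $J_i$.

A tensor power of $V$ is the direct sum of its traceless tensors and the span of tensors containing a copy of the invariant 2-tensor [Wey]. Both summands are stable under permutations. Inserting the invariant 2-tensor into two open slots of level $i$ contracts them with $\pm X_i^i$. Hence, in $A$,
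$$R_{i,m}(\mathbb S_{a,b}V)\subset R_{i,m}(V_{[a,b]})+J_{i,m-1}. \tag{2}$$

### Skew levels

For skew $j$, let $C(j,m)$ be the assertion that $\deg L_j^m\le\nu_j-m$ modulo $\mathfrak j$. By Proposition 3.1 it suffices to prove all these assertions.

First, $C(\kappa,m)$ holds for every $m$. If $\kappa=0$, apply (1) to $V$ itself, where $q^{\nu_0+1}=0$. If $\kappa=1$, note that $X_1^k=B_1X^{k-1}B_1^*$. So everything inserted into a level 1 Gram tensor comes from $V$ through $B_1$. Hence $J_1$ is generated by the Pfaffians of $\beta_1$ of size $n_1+2$. These form (d) if $c_1\ge2$, and vanish if $c_1=1$.

Now induct on $m$. For $j=\kappa+2t$ we have $L_\kappa=z^tL_j+P$ with $\deg P<t$. The binomial theorem and the assertions $C(j,m')$, $m'<m$, give
$$\deg\big(L_\kappa^m-z^{tm}L_j^m\big)\le\nu_j+(t-1)m \pmod{\mathfrak j}.$$
So $C(j,m)$ is equivalent to
$$\deg L_\kappa^m\le\nu_j+(t-1)m=\tfrac12\big(\delta_j(m)-\kappa m\big)-1 \pmod{\mathfrak j}.$$
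It therefore suffices to prove $C(j,m)$ for one skew $j$ minimizing $\delta_j(m)$. We have
$$\delta_{j+2}(m)-\delta_j(m)=2m-c_{j+1}-c_{j+2}. \tag{3}$$
If $2m\ge c_{\kappa+1}+c_{\kappa+2}$, then $\kappa$ is a minimizer and we are done. Otherwise a minimizer is the skew $i$ with $2\le i\le\lambda_1+1$ and $c_{i+1}+c_{i+2}<2m\le c_{i-1}+c_i$. There are three cases.

- If $2m>n_i+2$, then $J_{i,m}=J_{i,m-1}\subset\mathfrak j$.
- If $i=\lambda_1+1$, then $\lambda_1$ is symmetric and $c_{\lambda_1}=n_{\lambda_1-1}$ is even. So (b) contains the case $a=b=1$ at level $\lambda_1$. Thus $X^{\lambda_1}\equiv0$ and $J_i\subset\mathfrak j$.
- Otherwise $(i,m)$ occurs in (c), and (2) gives $J_{i,m}\subset\mathfrak j$.

### Symmetric levels

Let $i\ge1$ be symmetric. For nonnegative integers with $a+2s=b+2t=n_i+1$, define
$$\Theta^{a,b}(u\otimes w)=\big\langle X_i^{\wedge s}\wedge\bar u,\ X_i^{\wedge t}\wedge\bar w\big\rangle\qquad(u\in\Lambda^aV,\ w\in\Lambda^bV),$$
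viewing $X_i$ as a bivector. This is the Gram expression in which $s$ pairs of row slots and $t$ pairs of column slots are contracted with $Y$.

**Lemma 4.1.** *Let $a\ge b$ and $a+b=2m$. The restriction of $R_{i,m}$ to $\mathbb S_{a,b}V$ vanishes unless $n_i+1-a$ is even and nonnegative. In that case it is a nonzero scalar times the restriction of $\Theta^{a,b}$ to $\mathbb S_{a,b}V\subset\Lambda^aV\otimes\Lambda^bV$.*

*Proof.* Put $r=n_i+1-m$. The map $\xi\mapsto\Gamma_m(x\xi)$ on $\mathfrak{sl}(E)$ is homogeneous of degree $r$. It defines an $SL(E)$-map
$$\Phi:\operatorname{Sym}^r\mathfrak{sl}(E)\to A\otimes\Lambda^{2m}(V\otimes E)^*=\bigoplus_jA\otimes(\mathbb S_{m+j,m-j}V)^*\otimes\operatorname{Sym}^{2j}E .$$
The source contains $\operatorname{Sym}^{2j}E$ once if $r-j$ is even and nonnegative, and otherwise not at all. So $\Phi=\sum_j g_j\otimes p_j$, where $p_j$ is the projection to that summand. Take $j=a-m$, so that $r-j=n_i+1-a$.

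Up to nonzero scalars, $R_{i,m}=\Phi(\tau^r)$ and $\Theta^{a,b}=\Phi(e^sf^t)$, where $e,f$ are root vectors for $\tau$. It remains to see that $p_j$ kills neither argument.

The element $\tau^r$ generates the source, so $p_j(\tau^r)\ne0$. For the other argument, realize the source as functions on the 2-sphere, with $f=\bar e$. The $j$-th summand consists of the spherical harmonics of degree $j$ and contains $f^j$. Since $t=s+j$, the inner product of $e^sf^t$ with $f^j$ is $\int|e|^{2t}>0$. ∎

We prove $J_{i,m}\subset\mathfrak j$ by induction on $m$. By (2) and Lemma 4.1, we need only treat $\Theta^{a,b}$ when $b\le c_{i+1}$ or $a\ge c_i$.

Suppose $b\le c_{i+1}$. Then $2t>n_{i+1}$. In a tower with $d_{i+1}=n_{i+1}$, the bivector $X_i$ comes from $V_{i+1}$, so $X_i^{\wedge t}=0$. Hence $\Theta^{a,b}$ takes values in $J_{i+1}\subset\mathfrak j$.

Suppose $a\ge c_i$. Work in a tower that is large except that $\dim V_{i-1}=n_{i-1}$. Up to sign, $X_i$ is the image under $B_i$ of the invariant bivector $\omega$ of the symplectic space $V_{i-1}$. Since $2s+2a>n_{i-1}$, wedging with $\omega^{\wedge s}$ kills the primitive part of $\Lambda^aV_{i-1}$. The Lefschetz decomposition then gives constants $\alpha_k$ with
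$$\omega^{\wedge s}\wedge y=\sum_{k\ge1}\alpha_k\,\omega^{\wedge(s+k)}\wedge\iota^ky\qquad(y\in\Lambda^aV_{i-1}),$$
where $\iota$ is contraction with the form.

If $y$ is the image of $u\in\Lambda^aV$, then $\iota^ky$ is the image of an element of $A\otimes\Lambda^{a-2k}V$. So, modulo $J_{i-1}$, the values of $\Theta^{a,b}$ are $A$-combinations of values of the $\Theta^{a-2k,b}$ with $k\ge1$. They lie in $J_{i-1}+J_{i,m-1}\subset\mathfrak j$.

Thus (b), (c), (d) and all traces generate $I_\lambda$. The entries of $X^{\lambda_1}$ lie in $I_\lambda$, so by degree they lie in the ideal generated by (a)–(d). They generate the remaining traces. Hence (a)–(d) generate $I_\lambda$.

## 5. Minimality

The representations in (b)–(d) have distinct nonempty shapes, and those in (a) have distinct degrees. So it suffices to show that no listed space lies in $S_+I_\lambda$, where $S_+$ is the irrelevant ideal.

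**The traces.** The generators (b) and (c) have degree at least $n_i+i\ge\lambda_1$. Let $2k\le\lambda_1$. Take a semisimple element of $\mathfrak g$ whose nonzero eigenvalues are the $2k$-th roots of unity, each occurring once. The lower traces vanish on it, but $\operatorname{tr}X^{2k}$ does not. The generators (d) also vanish on it, because $2k\le n_1+1$ and $n_1$ is even in that case. So $\operatorname{tr}X^{2k}\notin S_+I_\lambda$.

**The other generators.** Fix one, with parameters $i,m$, shape $(a,b)$ and degree $p=\delta_i(m)$.

Let $\mathcal W$ be the space of formal multilinear expressions in $u_1,\dots,u_{2m}$ built from the symbols $\beta_k$, $k\ge0$, subject only to the symmetry of each $\beta_k$. A *Gram product of type $(j,m')$* is a level $j$ Gram expression with $2m'$ open slots, multiplied by $m-m'$ further factors $\beta_k$.

**Lemma 5.1.** *Suppose $\rho\in\mathcal W$, as a map $V^{\otimes2m}\to A$, takes values in $\sum_{j\ge1}J_{j,m_j}$. Then $\rho$ is a linear combination of Gram products of level $0$ and Gram products of types $(j,m')$ with $j\ge1$ and $m'\le m_j$.*

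*Proof.* Apply the FFT and SFT to $G$, and set closed cycles equal to zero. This shows that $\mathcal W\to\operatorname{Hom}_G(V^{\otimes2m},A)$ is onto, with kernel spanned by the level 0 Gram products.

By complete reducibility, an equivariant map into the given ideal lifts to the free $A$-module on its generating Gram expressions. By the FFT, it is then a sum of terms obtained by joining the open slots and the $u_s$ in pairs, through powers $X^k$. Joining two open slots of level $j$ contracts them with $\pm Y^{j+k}$. So each term is a Gram product of the stated kind. ∎

Suppose our generator lies in $S_+I_\lambda$. In $A$, it then lies in the ideal generated by the $R_{j,m'}$ of degree less than $p$. Let $\rho\in\mathcal W$ be the component of $R_{i,m}$ of symmetry type $(a,b)$ under $\mathfrak S_{2m}$. By (2), $\rho$ takes values in
$$\mathfrak b=J_{i,m-1}+\sum_{\delta_j(m')<p}J_{j,m'},$$
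where $j\ge1$ and $1\le m'\le\nu_j+1$. So Lemma 5.1 writes $\rho$ as a combination of Gram products of degree $p$. We construct an evaluation that contradicts this.

Take a point of $Z$ over $\mathcal O_\lambda$. Let $U$ be the orthogonal sum of $V_i$ with a line if $i$ is symmetric, and with a symplectic plane if $i$ is skew. Put $Y=X_i\oplus0$, so that $\operatorname{rank}Y^k=n_{i+k}$ for $k\ge1$. Define $\operatorname{ev}:\mathcal W\to(U^*)^{\otimes2m}$ by
$$\beta_k(u,v)\longmapsto\begin{cases}\langle u,Y^{k-i}v\rangle,&k\ge i,\\0,&k<i.\end{cases}$$

**We have $\operatorname{ev}\rho\ne0$.** For skew $i$, formula (1) identifies $\operatorname{ev}\rho$ with a nonzero multiple of $\Delta_{Y^2}^r q^{\nu_i+1}$, where $2r=n_i+2-2m$. Here $q^{\nu_i+1}$ is a volume form on $U$. The result is nonzero because $2r\le n_{i+2}=\operatorname{rank}Y^2$.

For symmetric $i$, the proof of Lemma 4.1 applies equally to $(U,Y)$. As $\dim U=n_i+1$, the form $\operatorname{ev}\Theta^{a,b}$ is the product of the linear forms
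$$u\mapsto\det(Y^{\wedge s}\wedge u),\qquad w\mapsto\det(Y^{\wedge t}\wedge w).$$
Both are nonzero, since $2s\le2t\le n_{i+1}=\operatorname{rank}Y$. So their product is nonzero on $(e_1\wedge\dots\wedge e_a)\otimes(e_1\wedge\dots\wedge e_b)$ for generic $e_1,\dots,e_a$. This tensor lies in $\mathbb S_{a,b}U$.

It remains to show that every Gram product occurring in $\rho$ evaluates to zero on tensors of type $(a,b)$.

**Levels $j>i$.** The form $\langle u,Y^{j-i}v\rangle$ has rank $n_j$. Apply (V) to the quotient of $U$ by its radical.

**A degree bound for $j\le i$.** A nonzero level $j$ Gram expression with $2m'$ open slots has degree at least $\delta_j(m')$. For skew $j$, this uses that contraction with an odd power of $Y$ gives zero. If a Gram product survives $\operatorname{ev}$, each further factor has degree at least $i$. Since $\delta_j$ has slope at most $i-1$, a surviving product of type $(j,m')$ has degree at least
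$$\delta_j(m')+i(m-m')\ \ge\ \delta_j(m)+(m-m'). \tag{4}$$

**Case (d).** At level $1$, only $m'<m$ occurs. At level $0$, we have $\delta_0(m)=p+c_1-1>p$. So (4) exceeds $p$ in both cases.

**Case (c).** By (3), $\delta_j(m)\ge p$ for skew $j$, with strict inequality for $j=\kappa$. For symmetric $j<i$,
$$\delta_j(m)=\delta_{j+1}(m)+c_{j+1}-1\ge\delta_{j+1}(m).$$
So $\delta_j(m)\ge p$ for all $j\le i$, strictly when $j\le\kappa$. For $\kappa<j\le i$, the function $\delta_j$ is nondecreasing, so only $m'<m$ occurs in $\mathfrak b$. Again (4) exceeds $p$.

**Case (b).** At level $i$, only $m'<m$ occurs, since $\delta_i$ is nondecreasing. So (4) exceeds $p$ there.

Now let $0\le j<i$, and let $F\subset U$ have dimension $a$. On $F[x]$ consider the form
$$(x^ku,x^lv)\longmapsto(-1)^k\operatorname{ev}\beta_{j+k+l}(u,v).$$
It has the type of $j$. Multiplication by $x$ is skew-adjoint, and is nilpotent modulo the radical. The radical contains $x^{i-j}\sum_l x^lv_l$ whenever $\sum_l Y^lv_l=0$. Since $a<c_i$, the rank of the form is at most
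$$(i-j)a+n_i+1\le(i-j)c_i+n_i\le n_j .$$
By (V), level $j$ Gram products evaluate to zero on $F^{\otimes2m}$. As $F$ varies, the span of these spaces contains all tensors of type $(a,b)$, because that shape has $a$ rows.

In every case $\operatorname{ev}\rho=0$, a contradiction. **This proves Theorem B.** ∎

## 6. Very even orbits

Let $\lambda$ be very even. We use the classical description of $\overline{\mathcal O}_\lambda$ by the inequalities $\operatorname{rank}x^j\le n_j$, and three further known facts.

**(K2)** [KP, §5] *The preimage $Z^\circ\subset Z$ of $\mathcal O_\lambda$ is a dense $G\times H$-orbit. The preimage of an orbit of codimension $2k$ in $\overline{\mathcal O}_\lambda$ has codimension at least $k$ in $Z$.*

**(K3)** [KP] *The closure of an $O(V)$-conjugacy class is seminormal.*

**(N)** [HJPS, §7] *Let $W$ be orthogonal of dimension $2n>0$. The scheme $\mathcal N$ of maps $C:\mathbb C^n\to W$ with $C^tC=0$ is a reduced complete intersection with two Cohen–Macaulay components $\mathcal N^\pm$. Their ideals in $\mathbb C[\mathcal N]$ are generated by the two Hodge eigencomponents of $\Lambda^nC$.*

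For odd $i<\lambda_1$ we have $n_{i-1}+n_{i+1}=2n_i$. The equation $\mu_i=0$ says that
$$C_i=(B_i^*,B_{i+1}):V_i\to V_{i-1}\oplus V_{i+1}$$
has isotropic image. It thus defines a scheme $\mathcal N_i$ as in (N).

Let $D_i\subset\mathbb C[\mathcal N_i^+]$ be the ideal of maximal minors of $C_i$. It is the isomorphic image of $\ker(\mathbb C[\mathcal N_i]\to\mathbb C[\mathcal N_i^-])$. By the depth lemma, it is a maximal Cohen–Macaulay module.

For a vector of signs $\epsilon$, let $Z^\epsilon\subset\prod_i\mathcal N_i^{\epsilon_i}$ be cut out by the $\mu_j$ with $j$ even. By (K1), these equations form a regular sequence, so $Z^\epsilon$ is Cohen–Macaulay of dimension $\dim Z$. On $Z^\circ$ each $C_i$ is injective, so $Z^\epsilon\cap Z^\circ$ is an open subscheme of $Z$. Hence $Z^\epsilon$ is generically reduced, and therefore reduced.

An element $(g_j)\in G\times H$ multiplies $\epsilon_i$ by $\det g_{i-1}\det g_{i+1}$. So the component group acts simply transitively on sign vectors, and each $Z^\epsilon$ is irreducible. Let $Z^+$ be the component with all signs positive, and let $\mathcal O^+$ be the $SO(V)$-orbit below it. Changing exactly one sign gives a component over the other orbit $\mathcal O^-$.

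For consecutive members $p<q$ of the set $\{0,\lambda_1,\lambda_2,\dots\}$, take the odd index $i=p+1$. Let $K$ be the set of these indices. For $i\in K$ put
$$\partial_i=\{x\in\overline{\mathcal O}_\lambda:\operatorname{rank}x^i<n_i\}.$$

**Lemma 6.1.** *The $\partial_i$ cover $\overline{\mathcal O}_\lambda\setminus\mathcal O_\lambda$. Their pairwise intersections have codimension at least $4$.*

*Proof.* For $x\in\overline{\mathcal O}_\lambda$, the function $j\mapsto n_j-\operatorname{rank}x^j$ is nonnegative and concave on $[p,q]$. It is even for odd $j$. So it either vanishes on $[p,q]$ or is at least $2$ at every interior integer. This proves the first claim.

It also shows that $\partial_i$ is the closure of the orbit obtained by replacing parts $q,q,p,p$ with $q-1,q-1,p+1,p+1$. Indeed, this replacement lowers the ranks by $2$ for $p<j<q$ and leaves the others unchanged. None of these closures contains another, and orbits have even dimension. The second claim follows. ∎

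Put $\mathfrak d=\prod_{i\in K}D_i\,\mathbb C[Z^+]$ and $M=\mathfrak d^{H^\circ}$, where $H^\circ$ is the identity component.

**Lemma 6.2.** *Pullback to $Z^+$ identifies $I(\mathcal O^-)/I_\lambda$ with $M$.*

*Proof.* Pullback is injective, since $Z^+$ dominates $\overline{\mathcal O^+}$. Let $f\in I(\mathcal O^-)$. It vanishes on the reduced component obtained by changing the $i$-th sign. So $f|_{Z^+}\in D_i\,\mathbb C[Z^+]$ for each $i$.

Consider the quotient of $\bigotimes_{i\in K}D_i\otimes\bigotimes_{i\notin K}\mathbb C[\mathcal N_i^+]$ by the even $\mu_j$. It is maximal Cohen–Macaulay over $\mathbb C[Z^+]$, hence torsion-free. It maps onto $\mathfrak d$, isomorphically over $Z^\circ$, so it equals $\mathfrak d$. By the depth lemma, $\mathfrak d$ is unmixed of height one.

The zero set of $D_i$ lies over $\partial_i$. By Lemma 6.1 and (K2), a height one prime contains at most one $D_i$ with $i\in K$. So $f|_{Z^+}$ lies in $\mathfrak d$ locally at every such prime. Therefore $f|_{Z^+}\in M$.

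Conversely, let $f\in M$. The map $Z^+/\!/H^\circ\to\overline{\mathcal O^+}$ is finite. It is bijective over $\mathcal O^+$, because the fibres of $Z^\circ\to\mathcal O_\lambda$ are $H$-orbits and $H/H^\circ$ acts freely on sign vectors.

Let $x\in\partial_i$. The fibre of $Z$ over $x$ contains a point where $C_i$ is not injective. To construct it, take the spaces $V/\ker x^j$ with the forms $\beta_j$, and add orthogonal summands on which all maps vanish. Non-injectivity is a closed $H$-stable condition, so it holds on the unique closed $H$-orbit in the fibre. Thus $f$ vanishes at every point of $Z^+/\!/H^\circ$ over $x$.

The function $(f,0)$ on $(Z^+/\!/H^\circ)\sqcup\overline{\mathcal O^-}$ is therefore constant on the fibres of the finite surjection to $\overline{\mathcal O}_\lambda$. By (K3), it descends to a regular function. ∎

**Lemma 6.3.** *Define $M$ as above using any set $K$ of odd indices below $\lambda_1$. Then $M$ is generated over $S$ by the coordinates of the elements of $(M\otimes\Lambda V)^{SO(V)}$.*

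*Proof.* Induct on $\lambda_1$, the case $V=0$ being trivial. Let $M'$ be the corresponding module for the tower starting at $V_2$. It is generated by the coordinates of the elements $\alpha\in(M'\otimes\Lambda V_2)^{SO(V_2)}$.

Take $H^\circ$-invariants in stages, leaving $SO(V_2)$ until last. The $Sp(V_1)$-invariants of $\mathbb C[\mathcal N_1^+]$ are generated by the entries of $X$, $B=B_2B_1$ and $X_2$. The generators of $D_1$ are already $Sp(V_1)$-invariant. Up to scalars, they are the entries of
$$\sigma=\Lambda(B_1^*)\circ\star\circ\Lambda(B_2^*):\Lambda V_2\to\Lambda V,$$
where $\star$ is the symplectic Hodge star of $V_1$.

By complete reducibility, $M$ is therefore generated over $S$ by:

- the pairings $\langle\psi,\alpha\rangle$, if $1\notin K$;
- the coordinates of $\sigma\Psi\alpha$, if $1\in K$.

Here $\psi$ and $\Psi$ are $SO(V_2)$-equivariant polynomial functions of $(B,X_2)$, with values in $\Lambda V_2$ and $\operatorname{End}(\Lambda V_2)$ respectively. Replacing $\alpha$ by $*\alpha$ where necessary, we may take them to be $O(V_2)$-equivariant. The scalar $O(V_2)$-invariants of $(B,X_2)$ come from $S$.

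Suppose $1\notin K$. By the FFT we may take $\psi=BX^{k_1}u_1\wedge\dots\wedge BX^{k_s}u_s\wedge\psi_0$, where $\psi_0$ is a wedge product of odd powers of $X_2$. Then $\langle\psi,\alpha\rangle$ is an $S$-combination of the coordinates of
$$\Lambda(B^*)\big(\iota(\psi_0)\alpha\big)\in(M\otimes\Lambda V)^{SO(V)},$$
where $\iota$ denotes contraction.

Suppose $1\in K$. Identify $\operatorname{End}(\Lambda V_2)$ with $\Lambda V_2\otimes\Lambda V_2$ through wedge products and contractions. By the FFT, $\Psi$ lies in the algebra generated over $S$ by the degree operator and the operators in the left column below, with $k\ge1$.

| Operator $\Psi$ on $\Lambda V_2$ | Operator $\widetilde\Psi$ on $\Lambda V$ |
|---|---|
| wedge with $Bu$ | contraction with $Xu$ |
| contraction with $Bu$ | wedge with $Xu$ |
| wedge with the bivector $X_2^k$, $k$ odd | contraction with $X^k$ |
| contraction with $X_2^k$, $k$ odd | wedge with $X^k$ |
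| derivation induced by $X_2^k$ | derivation induced by $X^k$ |

In each row, $\sigma\Psi=\pm\widetilde\Psi\sigma$ on every exterior power. The first four rows hold because $\star$ exchanges wedge product and contraction, together with
$$B_2^*B=B_1X,\qquad B_2^*X_2^kB_2=B_1X^kB_1^*,\qquad X_2^k=B_2X_1^{k-1}B_2^*,\qquad B_1^*X_1^{k-1}B_1=X^k .$$
The last row holds because the $B_j^*$ intertwine $X_2$, $X_1$ and $X$, and $\operatorname{tr}X_1^k=0$.

So the coordinates of $\sigma\Psi\alpha$ are $S$-combinations of the coordinates of the homogeneous components of $\sigma\alpha$. These components lie in $(M\otimes\Lambda V)^{SO(V)}$. ∎

*Proof of Theorem C.* By Lemmas 6.2 and 6.3 and complete reducibility, $I(\mathcal O^-)$ is generated by $I_\lambda$ and the coordinates of the $SO(V)$-covariants $\mathfrak g\to\Lambda^sV$ that vanish on $\mathcal O^-$. Since $-1\in SO(V)$, we have $s=2m$.

By the FFT, modulo the traces and the entries of $X^{\lambda_1}$, such a covariant has the form $F-*F'$ with $F\in\mathcal P_m$ and $F'\in\mathcal P_{N/2-m}$. By equivariance, it vanishes on $\mathcal O^-$ exactly when it vanishes at one point of $\mathcal O^-$. Conjugating by a reflection gives the statement for $\mathcal O^+$. ∎

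## References

- [BFR] R. Biagioli, S. Faridi, M. Rosas, *The defining ideals of conjugacy classes of nilpotent matrices and a conjecture of Weyman*, IMRN (2008), rnn117.
- [Br] A. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
- [DP] C. De Concini, C. Procesi, *Symmetric functions, conjugacy classes and the flag variety*, Invent. Math. 64 (1981).
- [H1] H. Huang, *Equations of Kalman varieties*, arXiv:1707.08699.
- [H2] H. Huang, *Minimal set of generators of ideals defining nilpotent orbit closures*, arXiv:2008.03166.
- [HJPS] M. Hochster, J. Jeffries, V. Pandey, A. K. Singh, *When are the natural embeddings of classical invariant rings pure?*, Forum Math. Sigma 11 (2023), arXiv:2210.09351.
- [Ho] D. K. Hoang, *Hikita conjecture for classical Lie algebras*, arXiv:2409.13914.
- [JS] B. Johnson, E. Sommers, *Equations for some nilpotent varieties*, arXiv:1706.04820.
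- [Ko] B. Kostant, *Lie group representations on polynomial rings*, Amer. J. Math. 85 (1963), 327–404.
- [KP] H. Kraft, C. Procesi, *On the geometry of conjugacy classes in classical groups*, Comment. Math. Helv. 57 (1982), 539–602.
- [P] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).
- [T] T. Tanisaki, *Defining ideals of the closures of the conjugacy classes and representations of the Weyl groups*, Tôhoku Math. J. 34 (1982), 575–585.
- [W1] J. Weyman, *The equations of conjugacy classes of nilpotent matrices*, Invent. Math. 98 (1989).
- [W2] J. Weyman, *Cohomology of Vector Bundles and Syzygies*, Cambridge University Press, 2003.
- [Wey] H. Weyl, *The Classical Groups*, Princeton University Press, 1939.
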